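# Near-linear time approximation of $p$-Wasserstein transportation for all supplies and spreads

Claude

*Autonomous unpublished manuscript*

**Abstract.** The input to the $p$-Wasserstein transportation problem is a set of $n$ points in $\mathbb R^d$ carrying two non-negative mass distributions of equal total. One distribution must be moved onto the other, and moving a unit of mass from $x$ to $y$ costs $|x-y|^p$.

For every fixed $d$ and $p\ge1$, we give a deterministic algorithm that returns a $(1+\varepsilon)$-approximate transportation map in $n(\varepsilon^{-1}\log n)^{O(1)}$ time. The masses are arbitrary real numbers, and the bound depends neither on them nor on the spread of the points. Such a bound was previously known only for $p=1$. The case of $p=2$ and unit masses answers a question of Lahn and Raghvendra on RMS matching, in every fixed dimension.

## 1 Introduction

Fix a dimension $d$ and a real exponent $p\ge1$. An instance of **$p$-Wasserstein transportation** consists of a set $P\subset\mathbb R^d$ of $n$ points and **supplies** $\mu,\nu:P\to\mathbb R_{\ge0}$ with equal totals. A **transportation map** from $\mu$ to $\nu$ is a function $\tau:P\times P\to\mathbb R_{\ge0}$ with row sums $\mu$ and column sums $\nu$. Its **cost** is $\sum_{x,y}\tau(x,y)|x-y|^p$, and $\mathrm{OPT}$ denotes the least possible cost.

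The number $\mathrm{OPT}^{1/p}$ is the $p$-Wasserstein distance between $\mu$ and $\nu$. The exponent $p=2$ is the usual choice in statistics, shape interpolation and machine learning. With unit supplies, that case is called RMS matching.

For $p=1$, approximation is well understood. Raghvendra and Agarwal [26] gave a near-linear time scheme for unit supplies. Khesin, Nikolov and Paramonov [17] handled general supplies through Sherman's preconditioning framework [27], in time that depends on the spread of $P$, the ratio of its largest to its smallest distance. Fox and Lu [9] removed that dependence. Deterministic versions followed [1, 10].

Much less is known for $p>1$. For RMS matching in the plane, Phillips and Agarwal [25] obtained a $(1+\varepsilon)$-approximation in $\tilde O(n^{3/2})$ time. Lahn and Raghvendra [19] improved this to $\tilde O(n^{5/4})$ and asked for near-linear time.

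General flow algorithms have since become faster. For integer supplies of total $U$, one can run an almost-linear time minimum cost flow algorithm [6, 4] on a directed graph built from well-separated pairs [5]. This takes $n^{1+o(1)}\log^{O(1)}U$ time for fixed $\varepsilon$; see [3, 14] for recent reductions of this kind. The flow algorithm of Dong *et al.* [7] is nearly linear when separators have size $O(\sqrt n)$, which limits its use here to the plane. It also needs bounded integer data. For real supplies, the best bound we know is the roughly quadratic one obtained from Orlin's algorithm [24] on the same sparse graph.

Two obstacles separate $p>1$ from $p=1$. First, many short moves cost less than one long move, and only the mass lying along the way limits their use. The flow problem therefore has capacities as well as lengths. Second, rounding to a randomly shifted grid no longer preserves costs in expectation, so a quadtree is not a good preconditioner.

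### 1.1 Our results and approach

**Theorem 1.1.** *Fix $d$ and $p\ge1$. There is a deterministic algorithm that, given $P$, real supplies $\mu,\nu$, and $\varepsilon\in(0,1]$, returns a transportation map of cost at most $(1+\varepsilon)\mathrm{OPT}$ in $n(\varepsilon^{-1}\log n)^{O(1)}$ time. The map has at most $2n-1$ non-zero entries, and it is integral if the supplies are.*

We start from the central idea of Fox and Lu [9], which builds on the *moats* of Agarwal *et al.* [2]. If grid boundaries stay away from very close pairs of points, then each quadtree level interacts with only logarithmically many others, however deep the tree is. Fox and Lu use this to bound a condition number. We use it to cut a capacitated flow problem into overlapping windows of levels, each with polynomially bounded numbers. Three passes over the windows solve the whole problem within a constant factor.

The flow problem must be undirected for our methods to apply, and we can only meet its constraints within a factor $1+\xi$. We express the availability of mass by one constraint per quadtree cell. The triangle inequality for the Wasserstein distance then shows that slightly violating these constraints is harmless.

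Within a window, we replace the quadtree preconditioner by a recursion on geometric separators. Each small piece of the graph is replaced by a few stars on its boundary vertices, approximately preserving both length and congestion. The graph shrinks by far more than the loss in accuracy, and boosting repairs that loss at every step. Recursing on vertex sparsifiers [23] in this way follows Kelner *et al.* [15].

We work on a real RAM with the floor, exponential and logarithm functions. The floor function only locates points in grids and rounds numbers to polylogarithmically many bits. The exponent in Theorem 1.1 depends on $d$ and $p$, and we have not optimized it. The case $p=\infty$ is not covered.

Section 2 builds the graph and reduces to windows. Section 3 solves the flow problem, and Section 4 turns the flow into a map.

## 2 Reduction to a constrained flow in a sparse graph

Hidden constants may depend on $d$ and $p$, and we assume $d\ge2$. Set $\xi=(\varepsilon/C_0)^p$ for a large constant $C_0$. We write $X\lesssim Y$ for $X\le(n/\xi)^{O(1)}Y$. Let $\rho=\mu+\nu$ and $W(\tau)=\mathrm{cost}(\tau)^{1/p}$.

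We use two standard operations on maps.

* To **glue** a map $\tau$ from $\mu$ to $\lambda$ with a map $\tau'$ from $\lambda$ to $\nu$, pair the incoming and outgoing entries at each point greedily. The result has no more entries than $\tau$ and $\tau'$ together. By Minkowski's inequality, its $W$ is at most $W(\tau)+W(\tau')$.
* To **thin** a map with $s$ entries, cancel cycles in its bipartite support without raising the cost. This takes $O(s\log s)$ time with dynamic trees [28]. The support becomes a forest, so the map is integral if its marginals are.

### 2.1 Construction of the sparse graph

Let $\mathcal T$ be a minimum spanning tree of a Euclidean 2-spanner of $P$, computed in $O(n\log n)$ time [5]. Every edge on the $\mathcal T$-path between $x$ and $y$ has length at most $2|x-y|$. We may assume $\mu\ne\nu$.

**Lemma 2.1.** *In $O(n\log n)$ time, we can do the following.*

1. *Find a map $\pi_0$ with $O(n)$ entries and cost $\lesssim\mathrm{OPT}$.*
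2. *Move $\mu$ and $\nu$ onto a subset of $P$, each by a map with $W\le\xi\,\mathrm{OPT}^{1/p}$, so that all distinct remaining points $x,y$ satisfy*
$$\rho(x)\gtrsim\mathrm{OPT}/|x-y|^p.\tag{1}$$

*Proof.* For $e\in\mathcal T$, let $g_e$ be the absolute value of the total of $\mu-\nu$ on one side of $e$. Put $Z_0=\sum_e g_e|e|^p$. At least $g_e$ mass travels a distance of at least $|e|/2$, so $\mathrm{OPT}\ge Z_0/(2^pn)$. Matching mass greedily from the leaves of $\mathcal T$ upward sends exactly $g_e$ across each edge $e$. By convexity, the resulting map $\pi_0$ costs at most $n^{p-1}Z_0$.

For the second part, let $\zeta=\xi^p/(2^pn^{2p+1})$. Merge clusters along the edges of $\mathcal T$ in order of increasing length. Suppose $e$ joins two clusters, and the lighter one has $\rho$-mass at most $\zeta Z_0/|e|^p$. In that case, move its mass to a remaining point of the other cluster. Each move has $W\le n(\zeta Z_0)^{1/p}$, so all moves together satisfy the claimed bound.

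A cluster with two remaining points is too heavy ever to be moved. For a point $x$ that remains at the end, consider the first edge $e$ that puts another remaining point in its cluster. Just before this merge, $x$ holds its cluster's entire mass, which exceeds $\zeta Z_0/|e|^p$. Every other remaining point is at distance at least $|e|/2$ from $x$. This proves (1). ∎

Gluing converts a map for the moved supplies back to the original ones at a loss of $1+O(\xi)$. We therefore assume (1) and recompute $\mathcal T$ and $\pi_0$.

A **level-$j$ cell** is a cube in a shifted grid of side $2^j$, where $j\in\mathbb Z$. All levels share one shift, chosen to create moats. (Fox and Lu [10] obtain deterministic moats differently, by warping the cells.)

**Lemma 2.2.** *For some $M\lesssim1$, we can find in $O(n\log n)$ time a shift such that the ends of each $e\in\mathcal T$ share a level-$j$ cell whenever $2^j\ge M|e|$.*

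*Proof.* Let $B$ be a power of two in $[8n,16n]$. Assign $e$ to the integer $i$ with $B^{i-2}<|e|\le B^{i-1}$. For $M\ge B^2$, it suffices that the grid of side $B^i$ does not cut $e$. In each coordinate, this forbids an interval of length at most $B^{i-1}$ modulo $B^i$.

Treat each coordinate separately, and process the occurring values of $i$ in decreasing order. Maintain an interval of length $B^i$ consisting of shifts that are good for the edges already processed. The edges assigned to $i$ remove at most an eighth of this interval, in at most $2n$ pieces. A free interval of length $B^{i-1}$ remains, and sorting finds it. ∎

We also take $M\ge10/\xi$. For each endpoint $x$ of each $e\in\mathcal T$, we **store** the level-$j$ cell of $x$ for all $j$ with $|e|/M\le2^j\le4M|e|$. The stored cells are the vertices of a graph $G$ with two kinds of edges.

* A **tree edge** joins each stored cell, except the highest, to its lowest stored proper ancestor. Its level is the level of that ancestor.
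* A level-$j$ **cross edge** joins any two level-$j$ stored cells whose centers are within distance $4\cdot2^j/\xi$.

**Lemma 2.3.** *The graph $G$ has $m=O(n\xi^{-d}\log(n/\xi))$ edges and can be built in $O(m\log m)$ time. Let $g=\lceil\log_2(10M/\xi)\rceil$.*

1. *Any two non-empty level-$j$ cells with centers within $4\cdot2^j/\xi$ are stored, as are the level-$(j+1)$ cells containing them.*
2. *Each leaf holds one point. The lower end of a level-$j$ tree edge holds exactly the points of a level-$(j-1)$ cell.*
3. *A cross edge whose ends lie in different level-$j$ cells has level greater than $j-g$.*

*Proof.* The edge count follows from the definition. For two cells as in Property 1, the $\mathcal T$-path between them has edges of length at most $10\cdot2^j/\xi$. An edge of this path leaves each of the two cells, and by Lemma 2.2 it is longer than $2^j/M$. This gives Property 1.

In particular, a cell with two non-empty children is stored together with those children. Also, the shortest edge of $\mathcal T$ at a point stores a cell containing only that point. Property 2 follows.

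For Property 3, let the cross edge have level $j'$. The level-$j$ grid cuts an edge of $\mathcal T$ of length at most $10\cdot2^{j'}/\xi$, so Lemma 2.2 gives $j'>j-g$.

To build $G$, sweep the occurring levels upward. Keep the point sets of the cells in a union-find structure, and look up neighboring cells in a dictionary. ∎

### 2.2 Reduction to constrained flow

A **network** $N$ is an undirected graph with capacities $u_e$ and lengths $\ell_e$. Orient its edges arbitrarily. A flow $f\in\mathbb R^E$ **routes** the demand $\operatorname{div}f$, its vector of net outflows. Its **congestion** is $\max_e|f_e|/u_e$, and its **length** is $\operatorname{len}(f)=\sum_e\ell_e|f_e|$. Let $K=K(N)$ be the set of flows whose congestion and length are both at most 1. Multiplying capacities and dividing lengths by $c$ gives a network $cN$ with $K(cN)=cK$.

For a potential $\phi$ on the vertices, define $\nabla\phi$ by $\langle f,\nabla\phi\rangle=\langle\operatorname{div}f,\phi\rangle$. We say $\phi$ **separates** a demand $b$ from a set of flows if $\langle b,\phi\rangle>\langle f,\nabla\phi\rangle$ for every $f$ in the set. No flow in that set then routes $b$. The definition immediately gives the following rule.

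> $(*)$ If $f\in c'K$ and $\phi$ separates $b-\operatorname{div}f$ from $(c+c')K$, then $\phi$ separates $b$ from $cK$.

An **$\alpha$-solver** takes $N$ and a real demand $b$. It returns either a flow in $\alpha K$ routing $b$, or a potential separating $b$ from $K$.

Now fix a guess $Z$ with $\mathrm{OPT}\lesssim Z\lesssim\mathrm{OPT}$. Put $\delta_j=Z/2^{jp}$ and $D_j=\sqrt d\,2^j$. We make $G$ into a network.

* A level-$j$ tree edge has length $D_j^p/Z$.
* A level-$j$ cross edge between cells with centers $c,c'$ has length $\big((|c-c'|+D_j)^p+4D_j^p\big)/Z$.
* An edge $e$ between $C$ and $C'$ has capacity $\min\{\rho(C),\rho(C'),1/\ell_e\}$.

The demand $b^*$ is $\mu(x)-\nu(x)$ at the leaf of $x$, and zero elsewhere. Each stored cell $C$ imposes the constraint
$$|f_{\mathrm{up}(C)}|+\sum_{\text{cross }e}n_C(e)\,|f_e|\le\rho(C).\tag{2}$$
Here $\mathrm{up}(C)$ is the tree edge above $C$, if there is one, and $n_C(e)$ counts the ends of $e$ in the subtree of $C$. After dividing by $\rho(C)$, we write these constraints as $A|f|\le\mathbf1$. The matrix $A$ may be dense. As in [9], a postorder traversal applies $A$ and a preorder traversal applies $A^T$, each in $O(m)$ time.

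Call a network on $G$ **graded** if every level-$j$ edge satisfies $\delta_j\lesssim u_e\lesssim\delta_j$ and $1\lesssim\ell_e\delta_j\lesssim1$.

**Lemma 2.4.** *The network above is graded, and $Au\le w\mathbf1$ for $w=O(\xi^{-d}\log(n/\xi))$. If $Z\ge(1+C_1\xi)\mathrm{OPT}$ for a suitable constant $C_1$, then some $f\in K$ with $A|f|\le\mathbf1$ routes $b^*$.*

*Proof.* Each end of a level-$j$ edge contains a point that has another point within distance $\lesssim2^j$. Gradedness follows from (1).

A level-$j$ cell $C'$ has $O(\xi^{-d})$ cross edges, each of capacity at most $\sum_{x\in C'}\min\{\rho(x),\delta_j\}$. If it has any, then (1) gives $\delta_j\lesssim\rho(x)$ for all $x\in C'$. The $\delta_j$ decrease geometrically, so summing over levels charges each point $x$ only $O(\rho(x)\log(n/\xi))$. This bounds $Au$.

For each pair $x\ne y$ of an optimal map, choose $j$ with $2^j\le\xi|x-y|<2^{j+1}$. Send the pair's mass up the tree to level $j$, over a cross edge, and down to $y$. This path has length $(1+O(\xi))|x-y|^p/Z$. Each unit of $\mu$ or $\nu$ in $C$ contributes at most 1 to the left side of (2), and other mass contributes nothing. The capacity constraints follow from (2) and $\operatorname{len}(f)\le1$. ∎

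### 2.3 Decomposition into subproblems of bounded range

A **$\beta$-split tree** of a graph recursively divides its edge set down to single edges. Each set $Y$ is divided into two parts of size at most $c_d|Y|$ that share at most $\beta|Y|^{1-1/d}$ vertices, where $c_d<1$ is a constant. A network has **range $\Lambda$** if its capacities and lengths lie in $[2^{-\Lambda},2^\Lambda]$. We always take $\Lambda$ to be at least the logarithm of the number of edges. The next lemma is proved in Section 3.3.

**Lemma 2.5.** *Networks with $m$ edges, range $\Lambda$ and a given $\beta$-split tree have a 2-solver running in $m(\beta\Lambda)^{O(1)}$ time.*

Graded networks have unbounded range. The moats let us apply Lemma 2.5 to them anyway. The contraction and rescaling below are in the spirit of weight reductions for shortest paths [18].

**Lemma 2.6.** *Graded networks on $G$ have an $O(1)$-solver running in $m(\xi^{-1}\log n)^{O(1)}$ time.*

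*Proof.* Choose an integer $h=O(\log(n/\xi))$ with $h>g$, so large that $2^h$ exceeds every factor hidden by $\lesssim$ below. None of these factors depends on $h$. Call a flow *negligible* if $|f_e|\lesssim2^{-h}\delta_j$ on every level-$j$ edge. Negligible flows lie in $K$. Choose $M_1\lesssim1$ so that, for every $j$, the edges of level at least $j-g$ have total capacity at most $M_1\delta_j$.

For a level-$j$ tree edge $e$, let $S_e$ be the set of vertices below it. By Lemma 2.3,
$$\text{every edge leaving }S_e\text{ has level in }[j-g,j].\tag{3}$$
We may assume the demand $b$ sums to zero, since otherwise a constant potential separates it. Its *tree flow* routes it by sending $b(S_e)$ up each tree edge $e$.

**Windows.** For an integer $a$, define the window $N_a$ as follows.

1. Contract all tree edges of level at most $ah$, naming each contracted subtree after its top cell.
2. Call tree edges with levels in $(ah,(a+6)h]$ and cross edges with levels in $[ah,(a+6)h]$ *inner*.
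3. Merge all vertices that meet no inner edge into one *ground* vertex.

Apart from loops and inner edges, two kinds of edges remain. Cross edges below level $ah$ have level above $ah-g$ and are parallel to level-$ah$ cross edges, by Lemma 2.3. Merge them into those edges, and call all level-$ah$ cross edges *bottom edges*. Tree edges above level $(a+6)h$ may join a vertex to the ground, and we call them *ground edges*.

Give bottom edges capacity $M_1\delta_{ah}$ and ground edges capacity $M_1\delta_{(a+6)h}$. Give each of these edges length $1/(m\cdot\text{capacity})$.

We use families of windows in which $a$ runs over one residue class modulo 7. Measure flow in $N_a$ in units of $\delta_{ah}$, and take the union of the non-empty windows with a common ground. The union has $O(m)$ edges and range $O(h)$.

Every flow in $K(N)$ projects to a flow in $2K$ of the union. A potential on the union, normalized to vanish at the ground, lifts to $N$ by summing its values over the windows. Hence a potential separating the projected demand from $2cK$ lifts to one separating $b$ from $cK(N)$. Projecting demands and lifting potentials take one tree traversal each.

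The union also has a good split tree. Give each level-$j$ inner edge a ball of radius $O(2^j/\xi)$ containing both of its cells. Give each ground edge the ball of an adjacent inner edge, and translate the windows far apart. No point lies in more than $k=O(h\xi^{-2d})$ balls.

For any $s$ of these balls, the algorithm of Eppstein, Miller and Teng [8] finds in $O(s)$ time a sphere that crosses $O(k^{1/d}s^{1-1/d})$ balls and has at most a constant fraction of them on either side. Assign the crossed balls so as to keep the sides balanced. A vertex shared by the two sides is the ground or an end of a crossed edge. Recursing gives an $O(k)$-split tree, so Lemma 2.5 applies.

**First pass.** Run the solver on the union of the windows $N_{7i}$, scaled by 2. If it returns a potential, we are done. Otherwise, let $f_1\in4K$ be its flow on the inner edges other than bottom edges, and put $b_1=b-\operatorname{div}f_1$.

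Let $e$ be a tree edge with level in $((7i+1)h,(7i+6)h]$. By (3), all edges leaving $S_e$ are inner edges of $N_{7i}$, and none is a bottom edge. No vertex of $S_e$ was merged into the ground. Flow conservation in the window therefore gives $b_1(S_e)=0$.

It follows that $b_1=\sum_ib^i$, where $b^i$ is the divergence of the tree flow of $b_1$ on levels in $((7i-1)h,(7i+1)h]$.

If $|b_1(S_e)|>5M_1\delta_j$ for some level-$j$ tree edge $e$, then by (3) a signed indicator of $S_e$ separates $b_1$ from $5K$, and we finish by $(*)$. So assume $|b_1(S_e)|\lesssim\delta_j$ for all such $e$. In particular, $\|b^i\|_1\lesssim\delta_{(7i-1)h}$.

**Second pass.** Run the solver with demand $b_1$ on the union of the windows $N_{7i-3}$, scaled by 10. A potential again finishes the proof by $(*)$. Otherwise we obtain a flow in $20K$ of the union. We claim that the demands $b^i$ can then be routed on the inner edges alone, with their original capacities and lengths, by a flow in $21K$.

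In $N_{7i-3}$, subtract the tree flow of $b_1$ from the ground edges. The result $F$ routes $b^i$ and carries $\lesssim\delta_{(7i+3)h}$ on the ground edges.

Contracting all tree edges of level at most $(7i+1)h$ turns $F$ into a circulation. Decompose this circulation into cycles that follow the direction of $F$, and remove those through the ground. The removed flow has total value $\lesssim\delta_{(7i+3)h}$. In the window itself, its divergence sums to zero on each of the newly contracted subtrees. We can therefore restore the demand $b^i$ using the tree edges of those subtrees, and this correction is negligible.

Finally, cancel all cycles in the window. No edge then carries more than $\|b^i\|_1\lesssim\delta_{(7i-1)h}$, which is negligible on the bottom edges. This proves the claim.

**Third pass.** Run the solver on those inner edges, scaled by 21, with the demands $b^i$. By the claim, it must return a flow $f_2\in42K$. Then $f_1+f_2\in46K$ routes $b$. ∎

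## 3 Approximating the constrained flow

For a potential $\phi$, define
$$\|\phi\|=\max_{f\in K}\langle f,\nabla\phi\rangle,\qquad\mathcal E(\phi)=\sum_eu_e(|\nabla\phi|_e-\ell_e)_+.$$
The first quantity is a fractional knapsack value and can be computed by sorting. The second is the maximum of $\langle f,\nabla\phi\rangle-\operatorname{len}(f)$ over flows of congestion at most 1. Consequently,
$$\|\phi\|\le1+\mathcal E(\phi),\qquad\text{and}\qquad\|\phi\|\le1\implies\mathcal E(\phi)\le1.\tag{4}$$
For the implication, note that such a flow satisfies $\langle f,\nabla\phi\rangle\le\max\{1,\operatorname{len}(f)\}\,\|\phi\|$.

### 3.1 The boosting framework

We first improve the length of a flow, adapting boosting for uncapacitated flows [27, 29] to capacities. We then enforce the remaining constraints by multiplicative weights, as in [11].

**Lemma 3.1.** *Let $N$ have $m$ edges, and let $A\ge0$ have $k$ rows with $Au\le w\mathbf1$ and $w\ge1$. For any $\xi\in(0,1)$ and demand $b$, with $O(\alpha^3w\xi^{-5}\log^2(m+k))$ calls to an $\alpha$-solver, we can find one of the following:*

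* *a flow $f$ routing $b$ with $\operatorname{len}(f)\le1+\xi$ and $A|f|\le(1+\xi)\mathbf1$;*
* *a potential separating $b$ from $\{f\in K:A|f|\le\mathbf1\}$.*

*Each call uses the same graph, capacities $4u$, and lengths between $\ell_e/2$ and $O(\alpha/\xi)\max\{\ell_e,w/u_e\}$. The other work per call is $O(m\log m+k)$, plus one application each of $A$ and $A^T$.*

*Proof.* **Inner loop.** For an arbitrary length function $\ell$, we show how to separate $b$ from $K$, or else route $b$ with length at most $1+\xi$ and congestion at most $5\alpha$.

The flows of $K$ are exactly the vectors $f_e=(x_e^+-x_e^-)/\ell_e$, where $x$ is a probability vector with one additional slack coordinate and $x_e^\pm\le u_e\ell_e$. Run entropy-regularized follow-the-leader on this set [13]. It produces $f_t\in K$ from the earlier gain vectors $g_1,\dots,g_{t-1}$. If $|g_t|\le\ell$ coordinatewise, it guarantees
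$$\sum_{t\le R}\langle g_t,f-f_t\rangle=O(\sqrt{R\log m})\quad\text{for all }f\in K.$$
Each iterate is a vector of exponential weights, scaled and truncated at the caps. It can be computed by sorting.

In round $t$, call the solver on $b-\operatorname{div}f_t$ with capacities $4u$ and lengths $\alpha\ell/\xi$. If it returns a flow, add that flow to $f_t$ and stop.

Otherwise it returns a potential. If this potential has norm zero, it separates $b$ from every set of flows. If not, scale it to norm $\xi/\alpha$ in the network of the call, and name it $\phi_t$. By (4),
$$\langle b-\operatorname{div}f_t,\phi_t\rangle>\xi/\alpha,\qquad\mathcal E(\phi_t)\le\xi/(4\alpha),$$
where $\mathcal E$ refers to $(u,\ell)$. Let $g_t$ be $\nabla\phi_t$ clipped to $[-\ell,\ell]$. For every $f\in K$,
$$\langle b-\operatorname{div}f,\phi_t\rangle>\frac\xi\alpha+\langle f_t-f,g_t\rangle-2\mathcal E(\phi_t)\ge\frac\xi{2\alpha}+\langle f_t-f,g_t\rangle.$$
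After $R=O(\alpha^2\xi^{-2}\log m)$ rounds, the sum of the right sides is positive. Thus $\sum_t\phi_t$ separates $b$ from $K$.

**Outer loop.** Let $a_0=\ell$, and let $a_1,\dots,a_k$ be the rows of $A$. Put $\omega=5\alpha w+4/\xi$. In round $t$, let $y$ be the probability vector with
$$y_i\propto\exp\Big(\frac\xi\omega\sum_{s<t}a_i\cdot|F_s|\Big).$$
Run the inner loop with lengths $(\sum_iy_ia_i+\xi\ell)/(1+\xi)$. Every $f\in K$ with $A|f|\le\mathbf1$ has length at most 1 in these lengths, so a separating potential is a valid answer.

Otherwise we get a flow $F_t$ routing $b$, with $\sum_iy_i\,a_i\cdot|F_t|\le(1+\xi)^2$ and $a_i\cdot|F_t|\le\omega$ for all $i$. The sum of the exponential weights then grows by a factor of at most $\exp(\xi(1+\xi)^3/\omega)$. After $\omega\xi^{-2}\ln(k+1)$ rounds, the average $f$ of the flows satisfies $a_i\cdot|f|\le(1+\xi)^3+\xi$ for every $i$. Dividing $\xi$ by a constant completes the proof. ∎

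Taking $A=\operatorname{diag}(1/u)$ and a constant $\xi$ turns an $\alpha$-solver into a 2-solver, using $O(\alpha^3\log^2m)$ calls.

### 3.2 Replacing a piece by stars

We use two known deterministic algorithms.

**Fact A** [4]. *A minimum cost flow in a directed graph with $s$ edges and integer data bounded by $2^{O(\Lambda)}$ can be computed in $s^{1+o(1)}\Lambda^{O(1)}$ time. The flow is integral.* Optimal dual potentials are distances in the residual graph, which one more such computation provides.

**Fact B** [22]. *Fix $\gamma>0$. Let a graph have $s^{O(1)}$ edges, and let its edge weights and its vertex weights $a$ be positive integers bounded by $s^{O(1)}$. Given $\delta\in(0,1]$, we can partition its vertex set $V$ in $O(s^\gamma)$ time per edge so that the edges between parts weigh at most $\delta a(V)$. Within each part $S$, every cut $(X,S\setminus X)$ weighs at least $\theta\min\{a(X),a(S\setminus X)\}$, where $\theta=\delta/\log^{O(1)}s$.*

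Fix a small constant $\gamma>0$, and consider a network with a set $T$ of **terminals**. An **$(a,D)$-routing** is a weighted collection of walks between terminals such that:

* each walk has length at most $D$;
* the load on each edge is at most its capacity;
* the walks with an end at $t$ weigh at most $a(t)$ in total.

Its **value** is its total weight. Given a partition of $T$, a demand on $T$ is **balanced** if it sums to zero on each part.

The next lemma combines the entropy analysis of cut-matching games [16] with isolating cuts [21]. It is related to length-constrained expander decompositions [12]. The feature we need is that the new weights $a'$ remain on the terminals.

**Lemma 3.2.** *Let $Y$ have at most $s$ edges, integer capacities in $[1,s]$, and lengths that are powers of two in $[2^{-\Lambda},2^\Lambda]$. Let $a:T\to\mathbb Z_{\ge0}$ satisfy $a(T)\le2s^2$, and let $D=2^{\pm O(\Lambda)}$ be a power of two. In $s^{1+\gamma}\Lambda^{O(1)}$ time, we can find a partition of $T$ and integer weights $a'\le a$ with $a'(T)\le s^{-\gamma/4}a(T)$, such that the following hold.*

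1. *Every balanced $b$ with $|b|\le a$ can be routed with congestion $O(s^\gamma)$ and length $O(s^\gamma D\|b\|_1)$.*
2. *For every $(a,D)$-routing $F$ of value $v$, there is an $(a',8D)$-routing $F'$ of value at most $v/9$ such that $b=\operatorname{div}F-9\operatorname{div}F'$ is balanced, $|b|\le5a$, and $\|b\|_1\le4v$.*

*Proof.* Ignore terminals of weight zero. Attach to each terminal $t$ a new leaf $\hat t$, by an edge of capacity $a(t)$ and length zero. We regard walks between terminals as running between these leaves.

For disjoint vertex sets $U_0,U_1$ and a *price* $L$, Fact A finds an integral flow from $U_0$ to $U_1$ of congestion at most 1 that maximizes $L\cdot\text{value}-\text{length}$. It also finds a dual solution $\psi$ with values in $[0,1]$, equal to 0 on $U_0$ and 1 on $U_1$. Put $\lambda_e=(|\nabla\psi|_e-\ell_e/L)_+$. Duality and complementary slackness give three properties:

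* $\sum_eu_e\lambda_e$ is at most the value of the flow;
* every edge with $\lambda_e>0$ is saturated;
* every path $Q$ in a decomposition of the flow has $\lambda(Q)+\ell(Q)/L=1$.

The $O(s)$ endpoint pairs of such a decomposition can be found in $O(s\log s)$ time. Process the vertices in topological order, merging and splitting lists of sources with the prefix split trees of [9].

**The partition.** Let $q=O(\log s)$ bits suffice to number the terminals, and set $\delta=s^{-\gamma/4}/(6q)$. Start with an empty weighted graph $\Gamma$ on $T$, and repeat the following round.

Partition $\Gamma$ by Fact B with parameter $\delta/4$, and number the parts. For each bit $j$, compute the flow above at price $16D$, from the leaves whose part has bit $j$ equal to 0 to the other leaves. Let $\psi_j,\lambda_j$ be its dual. If one of these flows has value at least $\delta a(T)$, add its endpoint pairs to $\Gamma$ as a weighted edge set $\Gamma'$. Otherwise stop.

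We claim that there are $R=O(\delta^{-1}\log s)$ rounds. For the analysis, give each terminal $x$ a distribution $p_x$ on $T$, initially concentrated at $x$. Adding $\Gamma'$ replaces $p_x$ by
$$p_x+\sum_y\frac{\Gamma'(x,y)}{2a(x)}(p_y-p_x).$$
The weighted entropy $\sum_xa(x)H(p_x)$ never exceeds $a(T)\ln|T|$. By concavity and Pinsker's inequality, the update increases it by at least $\sum_{xy}\Gamma'(x,y)\|p_x-p_y\|_1^2/4$.

Let $e(x)$ be the mass of $p_x$ outside the current part of $x$. Each earlier edge between current parts increased $\sum_xa(x)e(x)$ by at most its weight, and edges within parts did not change it. Hence $\sum_xa(x)e(x)\le\delta a(T)/4$.

Each new pair $xy$ joins different parts, so $\|p_x-p_y\|_1^2/4\ge1-2e(x)-2e(y)$. The degree of $x$ in $\Gamma'$ is at most $a(x)$. The entropy therefore increases by at least $\delta a(T)/2$, which proves the claim.

The graph $\Gamma$ has degrees at most $Ra$. It embeds into $Y$ with congestion $R$, along paths of length at most $16D$. Applying Lemma A.1 to each final part routes a balanced $b$ in $Y$ with congestion $\delta^{-2}\log^{O(1)}s$ and length $\delta^{-2}D\|b\|_1\log^{O(1)}s$. This proves Property 1.

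**The new weights.** Label each vertex $z$ by the bits $[\psi_j(z)\ge1/2]$ from the last round. Each leaf receives the number of its part. Call an edge a *border* if its ends have different labels. Form $Y'$ by replacing each border with two copies, one from each of its ends to a new sink.

Compute the flow $\Phi$ from all leaves to the sink at price $2D$, with dual $\lambda$. Let $a'(t)$ be the amount it sends out of $\hat t$.

A path of $\Phi$ corresponds to a walk in $Y$ that starts at a leaf and ends by crossing a border. Some $\psi_j$ changes by at least $1/2$ along this walk, and its length is at most $2D$. Its total under $\sum_j\lambda_j$ is therefore at least $3/8$. These walks have congestion at most 2 in $Y$, and $\sum_eu_e\lambda_{j,e}<\delta a(T)$ for each $j$. It follows that $a'(T)\le6q\delta a(T)=s^{-\gamma/4}a(T)$.

For Property 2, discard the walks of $F$ whose ends share a part. Any other walk has a prefix ending with its first border. In $Y'$, this prefix leads from a leaf to the sink and has length at most $D$. Its $\lambda$-total is therefore at least $1/2$.

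Choose an edge $e$ of the prefix with probability proportional to $\lambda_e$. Then choose a path $Q$ of $\Phi$ through $e$ with probability $\Phi(Q)/u_e$. These probabilities sum to 1, because $e$ is saturated. Paths in $Y'$ keep their label until they reach the sink, so $Q$ starts in the same part as the walk. Replace the beginning of the walk by the portion of $Q$ up to their meeting point at $e$. Do the same at the other end, and take expectations over all choices.

The new walks have length at most $5D$, and each end has stayed in its part. The prefixes and suffixes load an edge $e$ of $Y'$ by at most $2u_e$. So the total weight assigned to $Q$ is at most
$$\sum_{e\in Q}2u_e\cdot2\lambda_e\cdot\frac{\Phi(Q)}{u_e}\le4\Phi(Q).$$
The new walks thus have congestion at most $1+2\cdot4=9$ in $Y$, and their ends at $t$ weigh at most $4a'(t)$. Dividing them by 9 gives $F'$.

Each round applies Fact A $q$ times and applies Fact B, with exponent $\gamma/4$, to $O(Rs)$ edges. This gives the running time. ∎

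For networks $X,H$ with common terminals, write $X\preceq_\alpha H$ if the following holds. For every flow $f$ in $X$ with congestion at most 1 and divergence supported on $T$, some flow in $H$ has the same divergence, congestion at most $\alpha$, and length at most $\alpha\operatorname{len}(f)$.

**Lemma 3.3.** *Let $X$ have $s$ edges and range $\Lambda$, with capacities and lengths that are powers of two. In $s^{1+\gamma}\Lambda^{O(1)}$ time, we can build a union $H$ of stars with new centers and with leaves in $T$. It has $O(|T|\Lambda^2)$ edges and range $\Lambda+O(\log s)$, and $X\preceq_\alpha H\preceq_\alpha X$ for $\alpha=O(s^\gamma\Lambda^2)$.*

*Proof.* Consider the $O(\Lambda^2)$ pairs $(c,D)$ of powers of two such that $c$ is a possible capacity and $D$ is a possible path length rounded up. Let $Y_c$ consist of the edges with $u_e\ge c$, with capacities $\min\{u_e/c,s\}$. Let $a_0(t)$ be the weighted degree of $t$ in $Y_c$.

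Apply Lemma 3.2 to $(a_i,8^iD)$ for $i=0,1,\dots$, taking $a_{i+1}=a_i'$. The weights are integers, so they vanish after $O(1/\gamma)$ stages. For each part at stage $i$, create a star whose edge to $t$ has capacity $ca_i(t)$ and length $D$. Omit edges of capacity zero.

Decompose a flow in $X$ into paths between terminals, discarding cycles. Group the paths by their bottleneck capacity $c$ and rounded length $D$. Every path in a group contains an edge of capacity exactly $c$, so the group has value $v\le sc$. In units of $c$, it is therefore an $(a_0,D)$-routing in $Y_c$.

Repeated use of Property 2 writes the group's divergence as a sum of $O(1)$ demands, one per stage. The $i$th is balanced at stage $i$, is bounded by $5\cdot9^ica_i$, and has $\ell_1$ norm at most $4v$. The stars route these demands with congestion $O(1)$ and length $O(Dv)$. Different groups use different stars, so $X\preceq_{O(1)}H$.

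Conversely, a flow of congestion at most 1 on the stars of one triple $(c,D,i)$ defines a balanced demand $b$ with $|b|\le ca_i$. The length of that flow is $D\|b\|_1$. Route $b$ by Property 1, and sum over the $O(\Lambda^2)$ triples. ∎

### 3.3 Preconditioning by recursion

**Lemma 3.4.** *Let $N$ have $m$ edges and range $\Lambda$. Suppose its edges are partitioned into pieces of size at most $s$, and that the terminals of each piece include all vertices it shares with other pieces. Let $H$ be the union of the networks of Lemma 3.3 for the pieces, and let $\alpha$ be a power of two bounding their quality. Then $N$ has an $O(\alpha^2)$-solver that takes $ms^\gamma\Lambda^{O(1)}$ time, plus one call to a 2-solver on $32\alpha H$.*

*Proof.* Before building $H$, round capacities up and lengths down to powers of two. This enlarges $K$ by a factor of at most 2.

If $b$ has a non-zero sum on some component, or exceeds the total capacity at some vertex, a signed indicator separates it. Otherwise, let $\eta=2^{-C\Lambda}$ for a large integer constant $C$. Route $b$ on a spanning forest, and round that flow to multiples of $\eta$. This writes $b=b_1+\operatorname{div}z$ with $z\in K$ and all entries of $b_1$ in $\eta\mathbb Z$.

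**Moving the demand to the terminals.** In each piece, use Fact A to find a shortest flow of congestion at most 2 whose divergence agrees with $b_1$ at the non-terminals. To ensure feasibility, add edges of large capacity and length $3/\eta$ from the non-terminals to an extra terminal. Any use of these edges makes the length exceed 2.

Suppose the total length exceeds 2. The dual solutions then form a potential $\phi$, zero on the terminals, with $\langle b_1,\phi\rangle>2+2\mathcal E(\phi)$. By (4) and $(*)$, it separates $b$ from $K$.

Otherwise we have a flow $f_1\in2K$, and $b_2=b_1-\operatorname{div}f_1$ is supported on the terminals. Call the 2-solver on $32\alpha H$ with demand $b_2$.

**Lifting a flow.** If the solver returns a flow, round it to multiples of $\eta$, keeping the star centers balanced. In each piece, Lemma 3.3 and Fact A give a flow with the same divergence. Together, these flows lie in $O(\alpha^2)K$. Route the rounding error on a spanning forest, which takes a flow in $K$. Adding $z$ and $f_1$ gives the answer.

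**Lifting a potential.** Suppose the solver returns $\phi$. By Lemma 3.3, the components of $H$ and $N$ partition the terminals in the same way. So $b_2$ sums to zero on each component of $H$, and hence $\|\phi\|_H>0$. Scale $\phi$ so that $\|\phi\|_H=1/2$. Then $\langle b_2,\phi\rangle>16\alpha$.

After shifting $\phi$ on each component, its values are at most $2^{O(\Lambda)}$ in absolute value. Round them to multiples of $\eta$. Now $\|\phi\|_H\le1$ and $\langle b_2,\phi\rangle>8\alpha$, and (4) gives $\mathcal E_H(\phi)\le1$.

Extend $\phi/\alpha$ from the terminals into each piece $X$ so as to minimize $\mathcal E_X$. This is the dual of a minimum cost flow problem, so Fact A applies. The minimum equals
$$\max_f\big(\langle\operatorname{div}f,\phi\rangle/\alpha-\operatorname{len}(f)\big),$$
taken over flows in $X$ with congestion at most 1 and divergence on the terminals.

Let $H_X$ be the stars of $X$. Replace $f$ by the flow $f'$ given by $X\preceq_\alpha H_X$. Then $f'/\alpha$ has congestion at most 1 and length at most $\operatorname{len}(f)$, so the maximum is at most $\mathcal E_{H_X}(\phi)$.

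The extension $\psi$ thus has $\mathcal E_N(\psi)\le1$, so $\|\psi\|_N\le2$, while $\langle b_2,\psi\rangle>8$. It separates $b_2$ from $4K$. By $(*)$, it separates $b$ from $K$. ∎

*Proof of Lemma 2.5.* Set $\gamma=1/(100d)$, $r_1=(\beta\Lambda)^C$ and $r_{i+1}=r_i^2$, where $C$ is a large constant. We may assume $\beta\Lambda$ exceeds any given constant.

Let $\mathcal P_i$ consist of the maximal sets of the split tree with at most $r_i$ edges. Let $\partial X$ be the set of vertices that a set $X$ shares with the remaining edges. Charge each split of a set $Y$ with $|Y|>r_i$ evenly to the edges of $Y$. Each edge is charged a geometric series, so
$$\sum_{X\in\mathcal P_i}|\partial X|=O(\beta mr_i^{-1/d}).$$

At depth $i\ge1$ of the recursion, the network is a union of stars on the sets $\partial X$ for $X\in\mathcal P_i$. At depth 0, it is the input. We group its edges into pieces according to $\mathcal P_{i+1}$, giving the piece of $Y$ the terminals $\partial Y$. We then apply Lemma 3.1 to the solver of Lemma 3.4, whose one call is to depth $i+1$. The recursion ends when $\mathcal P_i$ is a single set, because that set has no terminals.

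Depth $i$ increases the range by $O(\log r_{i+1})$. The range therefore always stays within $\Lambda+O(\log(mr_1))$. For large $C$, all the fixed powers of the range and of $\beta$ that occur are at most $r_1^\gamma$. Writing $r=r_{i+1}$, we obtain the following bounds at depth $i$.

* Pieces have at most $r^2$ edges, and Lemma 3.3 has quality at most $r^{3\gamma}$.
* Lemma 3.4 gives an $r^{7\gamma}$-solver, and Lemma 3.1 calls it at most $r^{22\gamma}$ times.
* Each call spends at most $r^{3\gamma}$ time per edge outside the recursion.
* For $i\ge1$, the network has at most $mr_i^{\gamma-1/d}$ edges.

Since $r_1\cdots r_{i+1}\le r_{i+1}^2$, there are at most $r_{i+1}^{44\gamma}$ calls at depth $i$ in total. For $i\ge1$, they take time
$$mr_i^{\gamma-1/d}\,r_{i+1}^{47\gamma}=mr_i^{95\gamma-1/d}\le m.$$
Depth 0 takes $mr_1^{O(1)}$ time, and there are $O(\log\log m)$ depths. ∎

We can now solve the problem of Section 2.2. Apply Lemma 3.1 to the solver of Lemma 2.6. The networks in all its calls are graded, by Lemma 2.4.

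Try every power of $1+\xi$ within a suitable polynomial factor of $\mathrm{cost}(\pi_0)$ as the guess $Z$. Keep the smallest guess for which a flow is returned. By Lemma 2.4, it satisfies $Z\le(1+O(\xi))\mathrm{OPT}$. In $n(\xi^{-1}\log n)^{O(1)}$ time, we have found a flow $f$ routing $b^*$ with
$$\operatorname{len}(f)\le1+\xi,\qquad A|f|\le(1+\xi)\mathbf1.$$

## 4 Recovering a transportation map from the flow

The flow $f$ may use slightly more mass than is present. We first convert it to a map between padded supplies, moving mass in bulk by splitting prefixes off lists as in [9]. We then remove the padding.

**Lemma 4.1.** *In $O(m)$ time, we can compute a map $\tau$ from $\mu+\xi\rho$ to $\nu+\xi\rho$ with $O(m)$ entries and cost at most $Z\operatorname{len}(f)$.*

*Proof.* Let $\mathrm{out}(C)$ be the total flow on cross edges whose tails lie in the subtree of $C$. Define $\mathrm{in}(C)$ in the same way for heads, and let $t(C)$ be the upward flow on $\mathrm{up}(C)$. Conservation and the constraints give
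$$\mathrm{out}(C)-\mathrm{in}(C)+t(C)=\mu(C)-\nu(C),$$
$$\mathrm{out}(C)+\mathrm{in}(C)+|t(C)|\le(1+\xi)\rho(C).$$
Adding and subtracting them shows that $\mathrm{out}(C)\le(\mu+\xi\rho)(C)$ and $\mathrm{in}(C)\le(\nu+\xi\rho)(C)$.

Process the cells in postorder. For each cell, keep a list of its unused source mass and a list of its unused target mass, formed by concatenating the lists of its children. Each cross edge $e$ takes a prefix of mass $|f_e|$ from the source list at its tail and from the target list at its head. The inequalities above show that enough mass is available.

Pair the two prefixes of each cross edge. On a level-$j$ edge between centers $c,c'$, each unit costs at most $(|c-c'|+D_j)^p$. Taking a prefix splits at most one list entry, so the total work is $O(m)$.

Let $\mu',\nu'$ be the masses left over. Let $s(C)$ and $s'(C)$ be the source and target mass that cross edges at proper ancestors of $C$ took from $C$. Then
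$$(\mu'-\nu')(C)=t(C)-s(C)+s'(C).$$
Match $\mu'$ to $\nu'$ greedily in postorder. Exactly $|(\mu'-\nu')(C)|$ mass leaves $C$ unmatched. A unit matched at a non-leaf level-$j$ cell costs at most $D_j^p$. The total cost is therefore at most
$$Z\sum_C\ell_{\mathrm{up}(C)}\big(|t(C)|+s(C)+s'(C)\big).$$
The terms $|t(C)|$ are paid for by the tree edges in $Z\operatorname{len}(f)$. A unit on a level-$j$ cross edge contributes at most $2\sum_{i\le j}D_i^p\le4D_j^p$ to the other terms. The extra term in the length of that edge pays for this. ∎

**Lemma 4.2.** *From $\tau$, we can compute in $O(m\log^2(n/\xi))$ time a map $\pi$ from $\mu$ to $\nu$ with*
$$W(\pi)\le\frac{W(\tau)}{1-2\xi^{1/p}}+\xi\,\mathrm{OPT}^{1/p}.$$

*Proof.* Let $t=\xi/(1+2\xi)$ and $\mu_s=(1-s)\mu+s\nu$. Then $\tau/(1+2\xi)$ is a map from $\mu_t$ to $\mu_{1-t}$.

Suppose $\pi_k$ is any map from $\mu$ to $\nu$. Moving a $t$ fraction of $\mu$ by $\pi_k$, and leaving the rest in place, gives a map from $\mu$ to $\mu_t$ of cost $t\cdot\mathrm{cost}(\pi_k)$. In the same way, we get a map of that cost from $\mu_{1-t}$ to $\nu$. Glue the three maps and thin the result to obtain $\pi_{k+1}$. Then
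$$W(\pi_{k+1})\le W(\tau)+2\xi^{1/p}W(\pi_k).$$
We have $2\xi^{1/p}\le1/2$ and $\mathrm{cost}(\pi_0)\lesssim\mathrm{OPT}$, so $O(\log(n/\xi))$ iterations suffice. Each takes $O(m\log m)$ time. ∎

Lemmas 4.1 and 4.2 give a map of cost $(1+O(\xi^{1/p}))\mathrm{OPT}$. Glue it with the moves of Lemma 2.1, and thin it once more. For large $C_0$, the result costs at most $(1+\varepsilon)\mathrm{OPT}$ and is supported on a forest. This completes the proof of Theorem 1.1.

## A Short flows in expanders

The following is a single-commodity form of the routing theorem of Leighton and Rao [20].

**Lemma A.1.** *Let $\Gamma$ be a weighted graph on a set $S$ with positive integer vertex weights $a$, and let $\theta\le1\le R$. Suppose each $x$ has weighted degree at most $Ra(x)$, and each cut $(X,S\setminus X)$ weighs at least $\theta\min\{a(X),a(S\setminus X)\}$. Then every zero-sum $b$ with $|b|\le a$ is routed by a flow with $|f_e|\le8\Gamma_e/\theta$ and $\sum_e|f_e|\le k\|b\|_1$, where*
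$$k=O\big((R/\theta)\log(2Ra(S)/\theta)\big).$$

*Proof.* By duality, it suffices to show that every potential $\psi$ satisfies
$$\langle b,\psi\rangle\le k\|b\|_1+8\mathcal E/\theta,\qquad\text{where }\mathcal E=\sum_e\Gamma_e(|\nabla\psi|_e-1)_+.$$
Shift $\psi$ so that 0 is an $a$-weighted median. Let $V(t)=a(\{\psi>t\})$ and $I(t)=\int_t^\infty V$. Since $|b|\le a$, it is enough to prove $I(k)\le4\mathcal E/\theta$ and apply the same bound to $-\psi$.

For $t\ge0$, the cut around $\{\psi>t\}$ weighs at least $\theta V(t)$. Its edges with $|\nabla\psi|\le2$ weigh at most $R(V(t)-V(t+2))$. The weight of its other edges, integrated over all $t$, is at most $2\mathcal E$. Integrating from $t$ to infinity gives
$$\theta I(t)\le2RV(t)+2\mathcal E.$$

If $4RV(t)\le\theta I(t)$ for some $t\in[0,k-1]$, then $I(k)\le I(t)\le4\mathcal E/\theta$.

Otherwise, $I(0)<4Ra(S)/\theta$, and $I'=-V\le-\theta I/(4R)$ almost everywhere on $[0,k-1]$. Our choice of $k$ then gives $V(k)\le I(k-1)<1$. Since $V(k)$ is an integer, it is zero, and so $I(k)=0$. ∎
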